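\documentclass[12pt]{amsart}

\usepackage[matrix,arrow]{xy}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem*{thm*}{Theorem}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}
\newtheorem{remark}{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\W}{\mathbb W}
\newcommand{\Sph}{\mathbf S}
\newcommand{\V}{\mathscr V}
\newcommand{\ku}{\mathrm{kU}}
\newcommand{\uku}{\underline{\mathrm{kU}}}
\newcommand{\KU}{\mathrm{KU}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\Hh}{\mathrm H}
\newcommand{\B}{\mathrm B}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
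\newcommand{\uJ}{\underline J}
\newcommand{\Jet}{J^{\mathrm{et}}}
\newcommand{\triv}{\mathrm{triv}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\lla}{\longleftarrow}
\DeclareMathOperator{\pic}{pic}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}

\title{The coherent stable Adams conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the groups of Adams operations under which the stable complex $J$-homomorphism is coherently invariant, after localizing or completing at any set of primes. At odd primes every group has this property. At the prime $2$ there is exactly one obstruction, a class in the second cohomology of the group. For a group of $2$-adic units it vanishes if and only if the group does not map onto $(\Z/8)^\times$. In particular, the $2$-local homotopies $J\psi^3\simeq J$ and $J\psi^5\simeq J$ cannot be chosen to commute. The obstruction disappears when a cube root of unity is adjoined to the sphere.
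\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

\noindent
We begin with the objects that enter the stable Adams conjecture. Let $R$ be a subring of $\Q$, or the product of the rings $\Z_p$ over a nonempty set of primes. Write $\Sph_R$ and $\ku_R$ for the corresponding localizations, or products of completions, of the sphere spectrum and of connective K-theory. Form the pullback
\[ \xymatrix{
\uku_R \ar[d]\ar[r] & \Hh\Z \ar[d] \\
\ku_R \ar[r]& \Hh R.}
\]
For a connective $E_\infty$-ring $\Lambda$, let $\pic^{ev}\Lambda$ be the Picard spectrum of those $\Lambda$-modules that are equivalent to even suspensions of $\Lambda$. One-point compactification of complex vector spaces defines $J:\ku\to\pic^{ev}\Sph$. By lemma \ref{extend}, it induces a map
\[ \uJ : \uku_R\lra \pic^{ev}\Sph_R. \]

\medskip
\noindent
For $R=\Z_{(p)}$ and a single prime $q\neq p$, Bhattacharya and Kitchloo \cite{BhK2} show that $\uJ$ factors through the homotopy orbits of the Adams operation $\psi^q$, by a map taking a generator of $\pi_1$ to $q$. Now $\psi^q$ is part of an action of the whole group $R^\times$ on the $E_\infty$-ring $\ku_R$ (example \ref{adams}). The natural strengthening of their theorem is that $\uJ$ factors through the homotopy orbits of this action. We call this statement the \emph{coherent stable Adams conjecture}. It asks for homotopies $\uJ\psi^u\simeq \uJ$ for all $u$, compatible with one another to all orders. The following theorem decides it for every $R$, and for every group acting by Adams operations.

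\begin{thm*} (see Theorem \ref{main})
Let a group $G$ act on the $E_\infty$-ring $\ku_R$, and let $\chi:G\to R^\times$ be its character on $\pi_2$. The following are equivalent.
\begin{enumerate}
\item[(a)] There is a factorization
\[
\xymatrix{
\uku_R \ar[d]\ar[dr]^{\uJ} & \\
(\uku_R)_{hG} \ar[r]_{\uJ_G} & \pic^{ev}\Sph_R.}
\]
\item[(b)] There is such a factorization for which $\pi_1\uJ_G:G^{ab}\to R^\times$ is $\chi$.
\item[(c)] Either $2$ is invertible in $R$, or there is a function $c:G\to\Z_2$ with
\[ c(gh)=c(g)+\chi(g)c(h),\qquad c(g)\equiv \frac{\chi(g)^2-1}{8} \pmod 2 . \]
\end{enumerate}
If $G$ is abelian and $2$ is not invertible in $R$, these conditions hold if and only if $\chi:G\to(\Z/8)^\times$ is not surjective.
\end{thm*}

\noindent
The factorization of \cite{BhK2} is the case $R=\Z_{(p)}$, $G=\Z$. Here are some other cases.
\begin{enumerate}
\item For odd $p$, the coherent conjecture holds for $\Z_{(p)}$ and for $\Z_p$.
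\item It fails for $\Z_{(2)}$, for $\Z_2$ and for $\widehat\Z$. At the prime $2$, the map $\uJ$ factors through the orbits of the $\Z^2$-action given by $\psi^q$ and $\psi^r$ exactly when $q$ and $r$ do not generate $(\Z/8)^\times$.
\item It holds for $\Z[1/n]$ exactly when $n$ is even or all prime factors of $n$ are congruent to $\pm1$ modulo $8$.
\end{enumerate}
We also show that the failure at $2$ is removed by a quadratic extension of the target. With values in $\pic^{ev}\Sph_2[\omega]$, where $\omega$ is a primitive cube root of unity, $\uJ$ is coherently invariant under all of $\Z_2^\times$ (theorem \ref{omega}). We make no claim about the uniqueness of these factorizations.

\medskip
\noindent
The use of Galois symmetries in the Adams conjecture goes back to Quillen \cite{Q1} and Sullivan \cite{Su}. The stable conjecture was taken up by Friedlander in \cite{F1} and by Bhattacharya and Kitchloo in \cite{BhK}. Corrected statements and proofs are in \cite{F3} and \cite{BhK2}, whose main theorems concern one operation $\psi^q$ at a time. \'Etale forms of $J$ also appear in work of Clausen \cite{Cl} and of Bachmann, Burklund and Xu \cite{BBX}. The \'etale method gives invariance under an absolute Galois group. At an odd prime, it is a short step from there to $\Z_p^\times$ (theorem \ref{odd}). The substance of this article is at the prime $2$, where $\Z_2^\times$ is not procyclic. There the Galois method does not reach even the group generated by $-1$ and $9$, since an involution in an absolute Galois group generates its own centralizer. Difficulties at $2$ have long been known for the \emph{real} $J$-homomorphism (see \cite{MP}); we do not use them.

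\bigskip
\noindent
{\bf Outline of the main ideas:}

\noindent
Let $k=\overline\F_3$. The group $\Z_2^\times$ acts on the groupoid of $k$-vector spaces, with $3$ acting as a Galois symmetry and $-1$ as duality. The usual algebraic sphere $V/(V-0)$ is not invariant under duality. We replace it by the variety
\[ \{(t,x,y)\in \A^1\times V\times V^\ast \ : \ t^3-t=y(x)\}, \]
which is. Its $2$-adic stable homotopy type carries an action of $\Z/3$, and the $\omega$-eigenspace is the sphere of $V$. This is a spectral form of Deligne's cohomological treatment of exponential sums \cite[Sommes trig.]{De}. It gives a fully invariant version $F$ of $J$, with coefficients in $\Sph_2[\omega]$.

\smallskip
\noindent
The automorphism $\omega\mapsto\omega^2$ multiplies the function $y(x)$ by $2$. Rescaling by $\sqrt2$ undoes this, but $\sqrt 2$ is not Galois invariant. So the conjugate of $F$ is $F(\ell\otimes-)$, where $\ell$ is the line on which $\Z_2^\times$ acts as it does on $\sqrt2$. Condition (c) says that $\ell$ becomes $G$-equivariantly trivial after $2$-completion. When it holds, $F$ descends to $\Sph_2$.

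\smallskip
\noindent
For the converse, we show that every invariant map $f$ with coefficients in $\Sph_2$ satisfies $f(\ell\otimes-)\simeq f$. We do so by computing the Tate construction of $f(V)\otimes f(V)$ in two ways. This adapts the method by which Carmeli \cite{Ca} computes strict Picard spectra. The line $\ell$ enters because an orthogonal matrix that diagonalizes a transposition involves $\sqrt 2$. In terms of quadratic forms $\ell$ is $\langle 2\rangle$, which plays a related role in the work of Carmeli and Yuan \cite{CY} on the $K(1)$-local sphere. Finally, $K(1)$-localization shows that if $f$ refines $J$, then $f(\ell\otimes-)\simeq f$ forces $\ell$ to be trivial.

\bigskip
\noindent
{\bf Organization and conventions:}

\noindent
Section \ref{INV} defines the obstruction. Section \ref{ET} sets up the \'etale constructions and treats odd primes. Sections \ref{AS} and \ref{TD} prove sufficiency and necessity at $2$, and Section \ref{FS} assembles the primes. The $K(1)$-local input is in the appendix.

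\smallskip
\noindent
We work with $\infty$-categories \cite{HA}. All groups that act are regarded as discrete, including $\Z_p^\times$ and Galois groups. The $p$-completion of a spectrum $A$ is $A_p$. The category of $p$-complete spectra is $\Sp_p$, and tensor products in it are completed.

\section{Invariant maps and the obstruction class.}\label{INV}

\begin{defn}\label{invariant} (Invariant maps and their degree)

\noindent
Let $G$ act on a spectrum $A$, and let $E$ be a spectrum. An \emph{invariant map} $A\to E$ is a point of
\[ \Map(A,E)^{hG}=\Map(A_{hG},E). \]
It \emph{refines} $j:A\to E$ if its image in $\Map(A,E)$ is homotopic to $j$. Invariant (lax) symmetric monoidal functors are defined in the same way, as homotopy fixed points in the space of such functors.

If $G$ acts on $A$ by ring automorphisms, the unit gives a map $\Sigma^\infty_+\B G\to A_{hG}$. An invariant map then determines a homomorphism $G\to\pi_1E$, which we call its \emph{degree}.
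\end{defn}

\begin{example}\label{adams} (Adams operations)

\noindent
By the Goerss--Hopkins--Miller theorem \cite[Section 7]{GH}, the space of $E_\infty$-automorphisms of $\KU_p$ is the discrete group $\Z_p^\times$. The element $u$ is the Adams operation $\psi^u$, and it acts on $\pi_2$ by $u$. The same holds for $\ku_p$, by passing to $K(1)$-localizations and connective covers. Hence \emph{an action on the $E_\infty$-ring $\ku_p$ is determined by its character on $\pi_2$}.

This gives the action of $R^\times$ on $\ku_R$ when $R$ is a product of rings $\Z_p$. For $R\subseteq\Q$, Snaith's theorem \cite{Sn} gives $\KU_R\simeq(\Sph_R\otimes\Sigma^\infty_+K(R,2))[\beta^{-1}]$. The action of $R^\times$ on $K(R,2)$ then induces the action by Adams operations on $\KU_R$ and $\ku_R$.
\end{example}

\begin{defn}\label{P} (The completed $J$-homomorphism)

\noindent
For a connective $p$-complete $E_\infty$-ring $\Lambda$, let $P(\Lambda)=(\pic^{ev}\Lambda)_p$. Put $P_p=P(\Sph_p)$, and let $J_p:\ku_p\to P_p$ be the map induced by $J$. We have
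\[ \pi_0P_p=\Z_p,\qquad \pi_1P_p=1+p\Z_p,\qquad \pi_iP_p=\pi_{i-1}\Sph_p\quad (i\geq2). \]
We write $u\mapsto\bar u$ for the projection $\Z_p^\times\to\pi_1P_p$. For $p=2$ it is the identity.
\end{defn}

\begin{defn}\label{admissible} (Admissible characters)

\noindent
Let $\varepsilon:\Z_2^\times\to\Z/2$ be the homomorphism $u\mapsto(u^2-1)/8$. Given $\chi:G\to\Z_2^\times$, let $\Z_2(\chi)$ be the corresponding $G$-module. The \emph{obstruction class}
\[ o(\chi)\in H^2(G;\Z_2(\chi)) \]
is the image of $\varepsilon\chi\in H^1(G;\Z/2)$ under the connecting map of the sequence $0\to\Z_2(\chi)\xrightarrow{2}\Z_2(\chi)\to\Z/2\to0$. We call $\chi$ \emph{admissible} if $o(\chi)=0$. Equivalently, $\varepsilon\chi$ is the reduction of a crossed homomorphism $c:G\to\Z_2(\chi)$.
\end{defn}

\begin{lemma}\label{abelian}
If $\chi:G\to(\Z/8)^\times$ is not surjective, then $\chi$ is admissible. The converse holds if $G$ is abelian.
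\end{lemma}
\begin{proof}
If the image lies in $\{1,7\}$, $\{1,3\}$ or $\{1,5\}$, take $c$ to be $0$, $(\chi-1)/2$ or $(\chi-1)/4$ respectively. Conversely, let $g$ and $h$ commute, with $\chi(g)\equiv3$ and $\chi(h)\equiv5$ modulo $8$. A crossed homomorphism satisfies
\[ (\chi(g)-1)\,c(h)=(\chi(h)-1)\,c(g). \]
The right side is divisible by $4$, so $c(h)$ is even. But $\varepsilon\chi(h)=1$.
\end{proof}

\begin{remark}\label{kummer}
The $2$-adic cyclotomic character of $\Gal(\overline\Q/\Q)$ is admissible. Indeed $\sqrt2=\zeta_8+\zeta_8^{-1}$, so one may take for $c$ the Kummer cocycle of a compatible system of $2$-power roots of $2$. Our theorem thus shows that the Galois symmetry of $J_2$ descends to the Galois group of $\Q(\mu_{2^\infty},2^{1/2^\infty})$, but not to that of any abelian extension containing $\Q(\mu_{2^\infty})$.
\end{remark}

\section{From monoids of varieties to invariant maps.}\label{ET}

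\noindent
In this section we put the \'etale construction of $J$ from \cite{F3,BhK2} into a form that also applies to other varieties. Fix primes $p\neq q$. Let $k=\overline\F_q$, let $\W$ be its ring of Witt vectors, and choose an embedding $\W\subset\C$. A variety means a scheme of finite type over a field.

\begin{defn}\label{etale} (The $p$-adic stable homotopy type of a scheme)

\noindent
For a noetherian scheme $X$, let $\Pi X=\{X_\alpha\}$ be the $p$-profinite completion of its \'etale homotopy type. This is a pro-object in $p$-finite spaces \cite[Section 3]{DAG}. Define
\[ \Sph_p[X]=\lim_\alpha\,(\Sigma^\infty_+X_\alpha)_p. \]
The homotopy groups of the terms are finitely generated $\Z_p$-modules, so their higher derived limits vanish. It follows that $\Sph_p[X]$ is connective, and that its homology with $\Z/p^r$ coefficients is dual to $H^\ast_{et}(X;\Z/p^r)$.
\end{defn}

\noindent
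A map of $p$-profinite spaces is an equivalence if it is an isomorphism on mod $p$ cohomology \cite[Section 3.3]{DAG}. Standard theorems on \'etale cohomology therefore give the following facts.
\begin{enumerate}
\item[(E1)] $\Pi$ preserves finite products of varieties over $k$ or over $\C$. This is the K\"unneth formula \cite[Th.\ finitude, Corollaire 1.11]{De}.
\item[(E2)] For a complex variety $X$, the pro-space $\Pi X$ is naturally the $p$-profinite completion of $X(\C)$ \cite[Chapter 8]{F2}.
\item[(E3)] If $X$ is a finite product over $\W$ of schemes $\A^n$ and $\A^n-0$, then $\Pi X_k\to\Pi X\leftarrow\Pi X_\C$ are equivalences. This follows from homotopy invariance and the Gysin sequence, since $\W$ is strictly henselian.
\end{enumerate}
Functors that preserve finite products, and natural transformations between them, are canonically symmetric monoidal \cite[Section 2.4.1]{HA}. The functor $\{X_\alpha\}\mapsto\lim(\Sigma^\infty_+X_\alpha)_p$ is lax symmetric monoidal. So $\Sph_p[-]$ is a lax symmetric monoidal functor on $k$-varieties. The group $\Gal(k/\F_q)$ acts on the category of $k$-varieties by changing the structure map. Since $\Pi$ sees only the underlying scheme, this lax symmetric monoidal functor is invariant.

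\begin{defn}\label{V} (The groupoid $\V$)

\noindent
Let $\V=\coprod_{n\geq0}\B\GL_n(k)$, with block sum and Kronecker product. Its group completion is the $E_\infty$-ring $K=K(k)$. The group $\Gal(k/\F_q)$ acts on matrix entries, and $\tau(g)=(g^{T})^{-1}$ is an involution commuting with this action. Both preserve block sums and Kronecker products and fix permutation matrices. Hence $\Gal(k/\F_q)\times\langle\tau\rangle$ acts on the $E_\infty$-ring $K$.
\end{defn}

\noindent
The ring maps $K\leftarrow K(\W)\to\ku$ are $p$-adic equivalences. For the first this is Suslin's rigidity theorem \cite{Sus}. By Quillen \cite{Q2}, the homotopy of $K_p$ is $\Z_p$ in each even degree $\geq 0$ and zero otherwise. The second map hits the Bott element after completion, because $\B\mu_{p^\infty}\to\C P^\infty$ is a $p$-adic equivalence. It is therefore surjective, and hence bijective, on completed homotopy groups.

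\smallskip
\noindent
We use these maps to identify $K_p$ with $\ku_p$. The group $\pi_2K_p$ is the Tate module $T_p(k^\times)$. By example \ref{adams}, the action of definition \ref{V} becomes the action by Adams operations through the cyclotomic character, with $\tau$ acting as $\psi^{-1}$.

\begin{defn}\label{monoid} (Monoids of varieties)

\noindent
Let $\Gamma$ be a subgroup of $\Gal(k/\F_q)\times\langle\tau\rangle$. A \emph{$\Gamma$-monoid} $X$ consists of:
\begin{enumerate}
\item $k$-varieties $X_n$ for $n\geq0$, with actions of $\GL_n(k)\rtimes\Gamma$ that cover the action on $\mathrm{Spec}\,k$ through $\Gal(k/\F_q)$;
\item equivariant products $X_m\times X_n\to X_{m+n}$, which are associative, have a $\Gamma$-fixed unit in $X_0(k)$, and are commutative up to the block permutation matrix.
\end{enumerate}
An \emph{ideal} $U\subseteq X$ is a sequence of invariant open subvarieties $U_n\subseteq X_n$ such that $U_m\times X_n$ maps into $U_{m+n}$. We write $\Sph_p[X,U](n)$ for the cofiber of $\Sph_p[U_n]\to\Sph_p[X_n]$.
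\end{defn}

\begin{lemma}\label{lax}
$\Sph_p[X,U]:\V\to\Sp_p$ is a $\Gamma$-invariant lax symmetric monoidal functor, naturally in the pair $(X,U)$.
\end{lemma}
\begin{proof}
Make the poset $\Delta^1=\{0<1\}$ symmetric monoidal under multiplication. The pair defines a $\Gamma$-equivariant lax symmetric monoidal functor of ordinary categories, from $\V\times\Delta^1$ to $k$-varieties, by $(n,0)\mapsto U_n$ and $(n,1)\mapsto X_n$. Compose it with $\Sph_p[-]$. By the universal property of Day convolution \cite[Section 2.2.6]{HA}, we get an invariant lax symmetric monoidal functor from $\V$ to the category of arrows in $\Sp_p$ under the pushout product. Now apply the cofiber functor, which is symmetric monoidal.
\end{proof}

\noindent
The affine spaces $\A^n$ form a $\Gal(k/\F_q)$-monoid $\A$, with ideal $\A-0$. Put
\[ \Jet=\Sph_p[\A,\A-0]. \]

\begin{lemma}\label{Jet}
The functor $\Jet$ is symmetric monoidal, with values in even suspensions of $\Sph_p$. The resulting $\Gal(k/\F_q)$-invariant map $K\to\pic^{ev}\Sph_p$ has the cyclotomic character as its degree, and its $p$-completion refines $J_p$.
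\end{lemma}
\begin{proof}
The pair $(\A,\A-0)$ is defined over $\W$. By (E2) and (E3), the restriction of $\Jet$ to $\coprod\B\GL_n(\W)$ is equivalent, as a lax symmetric monoidal functor, to the functor sending $V$ to the $p$-completed cofiber of $\Sigma^\infty_+(V_\C-0)\to\Sigma^\infty_+V_\C$. This is the completed suspension spectrum of the one-point compactification of $V_\C$. The first assertion follows, and $\Jet$ agrees with $J$ on $K(\W)$. The degree is the action of the Galois group on the second homology group of $\Jet(1)$, which is $H_1^{et}(\A^1-0;\Z_p)=T_p(k^\times)$.
\end{proof}

\begin{thm}\label{odd}
For odd $p$, the map $J_p$ has a $\Z_p^\times$-invariant refinement of degree $u\mapsto\bar u$.
\end{thm}
\begin{proof}
By Dirichlet's theorem we may take $q$ to be a primitive root modulo $p^2$. The cyclotomic character $\widehat\Z=\Gal(k/\F_q)\to\Z_p^\times$ is then surjective. Its kernel $N$ is a closed subgroup of $\prod_{r\neq p}\Z_r$. So $N$ is uniquely $p$-divisible, and $\B N$ has the mod $p$ homology of a point. The action of $\widehat\Z$ on $\ku_p$ is pulled back from $\Z_p^\times$. Hence $(\ku_p)_{h\widehat\Z}\to(\ku_p)_{h\Z_p^\times}$ is a $p$-adic equivalence, being the $\Z_p^\times$-orbits of $\ku_p\otimes\Sigma^\infty_+\B N\to\ku_p$. As $P_p$ is $p$-complete, the invariant map of lemma \ref{Jet} extends along it.
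\end{proof}

\section{Artin--Schreier covers and the prime 2.}\label{AS}

\noindent
In this section and the next, $p=2$ and $q=3$. Let
\[ \Gamma=\Z_2\times\langle\tau\rangle\subset\Gal(k/\F_3)\times\langle\tau\rangle, \]
where $\Z_2$ is the pro-$2$ factor of $\widehat\Z$. The character of $\Gamma$ on $\pi_2K_2$ sends $(a,\tau^b)$ to $3^a(-1)^b$. It is an isomorphism, and we use it to identify $\Gamma$ with $\Z_2^\times$. Then $\varepsilon(a,\tau^b)$ is $a$ modulo $2$. Fix $\sqrt2\in k$. Since $2$ is not a square in $\F_3$, the Galois component of $\gamma\in\Gamma$ multiplies $\sqrt2$ by $(-1)^{\varepsilon(\gamma)}$.

\smallskip
\noindent
A group $G$ with a character $\chi:G\to\Z_2^\times$ acts on $\V$, $K$ and $\ku_2$ through $\Gamma$.

\begin{defn}\label{ell} (The line $\ell$)

\noindent
Let $\ell\in(\B k^\times)^{h\Gamma}\subset\V^{h\Gamma}$ be the line $k$, with the fixed point structure given by the cocycle $\gamma\mapsto(-1)^{\varepsilon(\gamma)}$. The trivial cocycle gives the unit $1$, and $\ell\otimes\ell\cong1$. For an invariant functor or map $f$ defined on $\V$, $K$ or $\ku_2$, write $\ell^\ast f=f(\ell\otimes-)$.
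\end{defn}

\noindent
Let $T=\Omega^\infty((\Sigma\Hh k^\times)_2)$. This is a $K(\Z_2,2)$ with a pointed $\Gamma$-action. The map $\B k^\times\to T$ is a mod $2$ homology equivalence. So $\B k^\times\to\Omega^\infty\ku_2$ extends uniquely to a $\Gamma$-equivariant map $T\to\Omega^\infty\ku_2$, which is an isomorphism on $\pi_2$.

\begin{lemma}\label{trivial}
The following are equivalent: $\chi$ is admissible; $\ell\simeq1$ in $T^{hG}$; $\ell\simeq 1$ in $(\Omega^\infty\ku_2)^{hG}$.
\end{lemma}
\begin{proof}
Completing the Kummer sequence $\mu_2\to k^\times\to k^\times$ gives a fiber sequence of pointed $G$-spaces
\[ \B\Z_2(\chi)\lra\B\mu_2\lra T, \]
whose first map is reduction modulo $2$. The point $\ell$ comes from the class $\varepsilon\chi\in H^1(G;\mu_2)=\pi_0(\B\mu_2)^{hG}$. Taking homotopy fixed points gives the first equivalence. For the second, $T$ maps by an equivalence to the second Postnikov section of the component of $1$ in $\Omega^\infty\ku_2$. So it is an equivariant retract of that component.
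\end{proof}

\begin{defn}\label{Y} (The Artin--Schreier monoid)

\noindent
Let
\[ Y_n=\{(t,x,y)\in\A^1\times\A^n\times\A^n \ :\ t^3-t=x\cdot y\}. \]
This variety is defined over $\F_3$, so the Galois group acts on it. For $g\in\GL_n(k)$ put
\[ g(t,x,y)=(t,gx,(g^T)^{-1}y),\qquad\tau(t,x,y)=(t,y,x). \]
Since $t^3-t$ is additive, there are products
\[ (t,x,y)(t',x',y')=(t+t',x\oplus x',y\oplus y'). \]
These formulas make $Y$ a $\Gamma$-monoid. Its term $Y_0$ is the constant group scheme $\Z/3$.
\end{defn}

\noindent
Let $\Lambda$ be the ring of spherical Witt vectors \cite[Example 5.2.7]{Ell} of $\kappa=\F_4$ or of $\kappa=\overline\F_2$. It is a $2$-complete $E_\infty$-ring with $\pi_\ast\Lambda=\pi_\ast\Sph_2\otimes_{\Z_2}W(\kappa)$, and the Frobenius of $\kappa$ lifts to an automorphism $\varphi$ of $\Lambda$. For $\kappa=\F_4$ this is the ring $\Sph_2[\omega]$.

\smallskip
\noindent
The group ring $\Sph_2[\Z/3]$ is \'etale over $\Sph_2$. So spaces of $E_\infty$-algebra maps out of it are discrete, and are computed on $\pi_0$ \cite[Section 7.5.4]{HA}. In particular, $\Gamma$ acts trivially on $\Sph_2[Y_0]=\Sph_2[\Z/3]$, and a primitive cube root of unity $\omega\in\pi_0\Lambda$ determines a map $\Sph_2[\Z/3]\to\Lambda$. A lax symmetric monoidal functor takes values in modules over its value at the unit. For a pair $(X,U)$ with $X_0=\Z/3$ and $U_0=\emptyset$, we may therefore define a lax symmetric monoidal functor from $\V$ to $\Lambda$-modules by
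\[ \Lambda_\omega[X,U]=\Lambda\otimes_{\Sph_2[\Z/3]}\Sph_2[X,U]. \]
Put $F=\Lambda_\omega[Y,\emptyset]$. It is $\Gamma$-invariant by lemma \ref{lax}.

\begin{lemma}\label{F}
After forgetting the action of $\Gamma$, there is an equivalence of lax symmetric monoidal functors $F\simeq\Lambda\otimes\Jet$. Hence $F$ defines a $\Gamma$-invariant map $K\to\pic^{ev}\Lambda$. Its degree is the inclusion $\Z_2^\times\subset(\pi_0\Lambda)^\times$.
\end{lemma}
\begin{proof}
Let $Y^\circ\subset Y$ be the ideal where $x\neq0$. Consider the maps of pairs
\begin{equation}\label{zigzag}
(Y,\emptyset)\lra(Y,Y^\circ)\lla(\Z/3\times\A,\ \Z/3\times(\A-0)),
\end{equation}
the second of which is $(t,x)\mapsto(t,x,0)$. They respect the products, the groups $\GL_n(k)$ and the Galois action. The value of $\Lambda_\omega$ on the last pair is $\Lambda\otimes\Jet$. We claim that $\Lambda_\omega$ takes both maps to equivalences.

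Where $x_j\neq0$, the equation of $Y_n$ can be solved for $y_j$. So the projection $x:Y_n^\circ\to\A^n-0$ is Zariski locally a product with $\A^n$, and it induces an equivalence on $\Sph_2[-]$. The projection is invariant under translation of $t$ by $\Z/3$. Hence $\Z/3$ acts trivially on $\pi_\ast\Sph_2[Y_n^\circ]$. Since $\omega-1$ is a unit, $\Lambda\otimes_{\Sph_2[\Z/3]}\Sph_2[Y_n^\circ]=0$. This handles the first map.

The variety $Y_n$ is \'etale over $\A^{2n}$. The complement of $Y_n^\circ$ is the smooth subvariety $Z=\Z/3\times0\times\A^n$, of codimension $n$. The subvariety $\Z/3\times\A^n\times0$ meets $Z$ transversally in $\Z/3\times0\times0$. Under the Gysin isomorphisms, the second map of \eqref{zigzag} induces on relative cohomology the restriction from $Z$ to this intersection. That restriction is an isomorphism, which proves the claim.

By \eqref{zigzag} and lemma \ref{Jet}, the degree is as stated on $\Z_2\subset\Gamma$. The degree of $\tau$ is $\pm1$. The quotient $Y_1/\tau$ is the affine plane with coordinates $t$ and $x+y$, so $\tau$ fixes no nonzero vector in $H^2_{et}(Y_1;\Q_2)$. Its degree is therefore $-1$.
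\end{proof}

\noindent
Write $\varphi_\ast$ for base change along $\varphi$. Since $\Lambda\otimes\Jet$ is extended from $\Sph_2$, lemma \ref{F} gives a non-equivariant equivalence $\varphi_\ast F\simeq F$. We call it the \emph{standard} equivalence.

\begin{lemma}\label{frob}
There is an equivalence $w:\varphi_\ast F\simeq\ell^\ast F$ of $\Gamma$-invariant symmetric monoidal functors. After forgetting the action of $\Gamma$, it is the composite of the standard equivalence with the automorphism induced by the scalar $\sqrt2\in k^\times$.
\end{lemma}
\begin{proof}
We have $\varphi(\omega)=\omega^{-1}$. So an isomorphism of pairs $(X,U)\to(X',U')$ that is $t\mapsto-t$ in degree zero induces an equivalence $\varphi_\ast\Lambda_\omega[X,U]\simeq\Lambda_\omega[X',U']$.

The automorphism $w_0(t,x,y)=(-t,x,-y)$ acts on the whole of \eqref{zigzag}. On the last pair it is the product of the inversion of $\Z/3$ with the identity of $\A$. It therefore induces the standard equivalence.

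Now compose $w_0$ with the action of the scalar matrix $\sqrt2$. Since $2=-1$ in $k$, the result is
\[ w(t,x,y)=(-t,\sqrt2\,x,\sqrt2\,y). \]
This commutes with the products, with $\GL_n(k)$ and with $\tau$. For any $\gamma\in\Gamma$, the conjugate $\gamma w\gamma^{-1}$ is the composite of $w$ with the scalar matrix $(-1)^{\varepsilon(\gamma)}$. So $w$ is an isomorphism of $\Gamma$-monoids $Y\to Y'$, where $Y'$ is $Y$ with the action of each $\gamma$ multiplied by this scalar. As an equivariant functor on $\V$, the monoid $Y'$ is $Y(\ell\otimes-)$. Hence $\Lambda_\omega[Y',\emptyset]=\ell^\ast F$.
\end{proof}

\begin{thm}\label{sufficient}
If $\chi:G\to\Z_2^\times$ is admissible, then $J_2$ has a $G$-invariant refinement of degree $\chi$.
\end{thm}
\begin{proof}
Take $\kappa=\overline\F_2$. Then $\pi_0P(\Lambda)=\Z_2$ and $\pi_1P(\Lambda)=1+2W(\kappa)$, while $\pi_iP(\Lambda)=\pi_{i-1}\Sph_2\otimes W(\kappa)$ for $i\geq2$. The map $z\mapsto z^2-z$ on $\kappa$ is surjective with kernel $\F_2$. Filtering by powers of $2$, we find that $\varphi-1$ is surjective on $\pi_iP(\Lambda)$ for $i\geq1$, and has kernel $\pi_iP_2$ for $i\geq0$. So $P_2$ is the connective cover of the equalizer of $\varphi$ and the identity on $P(\Lambda)$.

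Put $M=\Map(\ku_2,P(\Lambda))$. It follows that a map $\ku_2\to P_2$ is a point $f\in M$ together with a path from $\varphi_\ast f$ to $f$. An invariant map is the same data in $M^{hG}$. The map $J_2$ corresponds to $F$ with the standard equivalence.

Since $F$ is invariant, the composite
\[ a:T\lra\Omega^\infty\ku_2\lra M,\qquad z\mapsto F(z\cdot-), \]
is equivariant. It sends the fixed points $1$ and $\ell$ to $F$ and $\ell^\ast F$. By lemma \ref{trivial} there is a path $h$ from $\ell$ to $1$ in $T^{hG}$. The path
\[ \varphi_\ast F\xrightarrow{\ w\ }\ell^\ast F\xrightarrow{\ a(h)\ }F \]
in $M^{hG}$ defines an invariant map $\ku_2\to P_2$.

Now forget the action. Then $h$ is a loop in $T$, and so is the scalar $\sqrt2$. By lemma \ref{frob}, our path differs from the standard equivalence by the image under $a$ of a loop in $T$. Since $T$ is simply connected, the two paths are homotopic. So the invariant map refines $J_2$. Its degree is $\chi$ by lemma \ref{F}, because $\pi_1P_2\to\pi_1P(\Lambda)$ is injective.
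\end{proof}

\section{The Tate diagonal and the necessity of the obstruction.}\label{TD}

\noindent
For a bounded below $2$-complete spectrum $Z$ with an action of the group $C_2$ of order two, write $t(Z)=Z^{tC_2}$. This is a lax symmetric monoidal functor with values in $\Sp_2$ \cite[Lemma I.2.9, Theorem I.3.1]{NS}. Write $X^{\triv}$ for $X$ with the trivial action. There are lax symmetric monoidal transformations
\begin{equation}\label{tate}
X\to t(X\otimes X),\qquad X\to t(X^{\triv}),\qquad X\otimes t(Z)\to t(X^{\triv}\otimes Z).
\end{equation}
The first is the Tate diagonal, in which $C_2$ exchanges the factors \cite[Proposition III.3.1]{NS}. All three are equivalences when $X$ is a suspension of $\Sph_2$. For the first two this is Lin's theorem \cite{Lin}, \cite[Theorem III.1.7]{NS}. For the third it follows from exactness.

\begin{lemma}\label{shear}
Let $m:C_2\times C_2\to C_2$ be the multiplication, and let $t_1(m^\ast Z)$ be the $C_2$-spectrum obtained by applying $t$ along the first factor. Then $t_1(m^\ast Z)\simeq t(Z)^{\triv}$, as lax symmetric monoidal functors of $Z$.
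\end{lemma}
\begin{proof}
The transformation $Z^{hC_2}\to Z^{tC_2}$ is defined in terms of the unpointed space $\B C_2$, and its space of lax symmetric monoidal refinements is contractible \cite[Theorem I.3.1]{NS}. So the fiberwise Tate construction along a fibration with fiber $\B C_2$ is natural for equivalences of fibrations, as a lax symmetric monoidal functor (compare \cite[Corollary I.3.9]{NS}). The automorphism $(a,b)\mapsto(ab,b)$ of $C_2\times C_2$ lies over the second projection, and its composite with the first projection $\mathrm{pr}_1$ is $m$. Hence $t_1(m^\ast Z)\simeq t_1(\mathrm{pr}_1^\ast Z)=t(Z)^{\triv}$.
\end{proof}

\noindent
Let $s$ be the sign representation of $C_2$ on $k$, and let $\rho$ be the permutation representation on $k^2$. Their matrices are fixed by $\Gamma$, so both are $\Gamma$-fixed objects of $\mathrm{Fun}(\B C_2,\V)$.

\begin{lemma}\label{regular}
There is an isomorphism $\rho\cong\ell\oplus(\ell\otimes s)$ in $\mathrm{Fun}(\B C_2,\V)^{h\Gamma}$.
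\end{lemma}
\begin{proof}
The matrix
\[ Q=\frac1{\sqrt2}\begin{pmatrix}1&1\\1&-1\end{pmatrix} \]
conjugates the transposition to $\mathrm{diag}(1,-1)$. It is orthogonal, hence fixed by $\tau$. Therefore $\gamma(Q)=(-1)^{\varepsilon(\gamma)}Q$ for all $\gamma\in\Gamma$, which is the required compatibility with the fixed point structures.
\end{proof}

\noindent
Fix any $\chi:G\to\Z_2^\times$, and consider the abelian group
\[ \mathscr A=\pi_0\Map(K_{hG},\pic^{ev}\Sph_2). \]
Its elements are the equivalence classes of $G$-invariant symmetric monoidal functors from $\V$ to even suspensions of $\Sph_2$. Addition is the pointwise tensor product, and $\ell^\ast$ is an involution of $\mathscr A$.

\begin{lemma}\label{twist}
Every $f\in\mathscr A$ satisfies $3(\ell^\ast f-f)=0$.
\end{lemma}
\begin{proof}
Define an invariant lax symmetric monoidal functor $\Theta f:\V\to\Sp_2$ by
\[ (\Theta f)(V)=t\big(f(V\otimes s)\big). \]
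All equivalences in this proof are equivalences of $G$-invariant lax symmetric monoidal functors of $V$.

The representation $V\otimes\rho$ is $V\oplus V$ with the summands exchanged. Since $f$ is symmetric monoidal, lemma \ref{regular} gives equivalences of $C_2$-spectra
\[ f(V)\otimes f(V)\simeq f(V\otimes\rho)\simeq f(\ell\otimes V)^{\triv}\otimes f(\ell\otimes V\otimes s). \]
Apply $t$ and use the first and third maps of \eqref{tate}. We get
\[ f\simeq\ell^\ast f\otimes\ell^\ast\Theta f. \]
The functor $\ell^\ast f$ is invertible under the pointwise tensor product. So $\Theta f$ is again an element of $\mathscr A$, and as operators on $\mathscr A$ we have
\begin{equation}\label{theta}
\Theta=\ell^\ast-1.
\end{equation}

The external tensor square of $s$ is $m^\ast s$. Lemma \ref{shear} therefore gives
\[ (\Theta f)(V\otimes s)=t_1\big(m^\ast f(V\otimes s)\big)\simeq(\Theta f)(V)^{\triv}. \]
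Apply $t$ and use the second map of \eqref{tate}. We find that $\Theta^2=\Theta$. On the other hand, \eqref{theta} and $(\ell^\ast)^2=1$ give $\Theta^2=-2\Theta$. Hence $3\Theta=0$.
\end{proof}

\begin{thm}\label{necessary}
If $J_2$ has a $G$-invariant refinement, of any degree, then $\chi$ is admissible.
\end{thm}
\begin{proof}
Let $f$ be such a refinement. The spectrum $\pic^{ev}\Sph_2$ is the pullback of $P_2\to\Hh\Z_2\leftarrow\Hh\Z$, and $f$ takes $\pi_0(K_{hG})=\Z$ into $\Z\subset\pi_0P_2$. So the restriction of $f$ to $K$ lifts to an element of $\mathscr A$. Since $P_2$ is $2$-complete, lemma \ref{twist} shows that $\ell^\ast f\simeq f$ as invariant maps $\ku_2\to P_2$.

Now consider the $G$-equivariant map
\[ \Omega^\infty\ku_2\lra\Map(\ku_2,L_{K(1)}P_2),\qquad z\mapsto f(z\cdot-). \]
Its underlying map is an equivalence by lemma \ref{generator}. So it is an equivalence on homotopy fixed points. It sends $1$ to $f$ and $\ell$ to $\ell^\ast f$. Hence $\ell\simeq1$ in $(\Omega^\infty\ku_2)^{hG}$, and $\chi$ is admissible by lemma \ref{trivial}.
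\end{proof}

\section{Assembling the primes and the coherent stable Adams conjecture.}\label{FS}

\noindent
Let $R$ be as in the introduction, and let $\mathscr P$ be the set of primes that are not invertible in $R$. The positive stable stems are finite, so the top map in the square
\begin{equation}\label{fracture}
\xymatrix{
\pic^{ev}\Sph_R\ar[r]\ar[d] & \prod_{p\in\mathscr P}P_p\ar[d]\\
\tau_{\leq1}\pic^{ev}\Sph_R\ar[r] & \prod_{p\in\mathscr P}\tau_{\leq1}P_p}
\end{equation}
is an isomorphism on $\pi_i$ for $i\geq2$. The square is therefore a pullback.

\begin{lemma}\label{extend}
Up to homotopy, the composite $\ku\xrightarrow{J}\pic^{ev}\Sph\to\pic^{ev}\Sph_R$ extends uniquely to a map $\uJ$ on $\uku_R$. For $p\in\mathscr P$, the $p$-completion of $\uku_R$ is $\ku_p$, and $\uJ$ induces $J_p$.
\end{lemma}
\begin{proof}
The cofiber $C$ of $\ku\to\uku_R$ has homotopy $R/\Z$ in positive even degrees and zero otherwise. This group is divisible, and it is uniquely $p$-divisible for $p\in\mathscr P$. So $C_p=0$ for these primes. By \eqref{fracture}, maps from $C$ and from $\Sigma^{-1}C$ to $\pic^{ev}\Sph_R$ are the same as maps to its $1$-truncation. The groups of such maps are $0$ and $\Hom(R/\Z,R^\times)$. The latter vanishes because $R^\times$ has no nontrivial divisible subgroup.
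\end{proof}

\noindent
Let $G$ act on the $E_\infty$-ring $\ku_R$. It acts trivially on the ring $R$, and so it acts on $\uku_R$. The invariant map $\uku_R\to\Hh\Z$ has $2$-connective fiber, whence $\pi_1((\uku_R)_{hG})=G^{ab}$.

\begin{lemma}\label{truncated}
Let $E$ be a spectrum with homotopy only in degrees $0$ and $1$, and let $j:\uku_R\to E$ be a map. The degree identifies the space of extensions of $j$ to $(\uku_R)_{hG}$ with the set $\Hom(G,\pi_1E)$.
\end{lemma}
\begin{proof}
The $G$-space $\Map(\uku_R,E)$ is $\Map(\Hh\Z,E)$ with the trivial action. Each of its components is a $K(\pi_1E,1)$. So the space of extensions is the space of pointed maps from $\B G$ to $K(\pi_1E,1)$.
\end{proof}

\begin{thm}\label{main}
Let a group $G$ act on the $E_\infty$-ring $\ku_R$, with character $\chi:G\to R^\times$ on $\pi_2$. The following are equivalent.
\begin{enumerate}
\item[(a)] $\uJ$ factors through a map $\uJ_G:(\uku_R)_{hG}\to\pic^{ev}\Sph_R$.
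\item[(b)] There is such a factorization for which $\pi_1\uJ_G:G^{ab}\to R^\times$ is $\chi$.
\item[(c)] Either $2$ is invertible in $R$, or the character $G\to R^\times\to\Z_2^\times$ is admissible.
\end{enumerate}
If $G$ is abelian and $2$ is not invertible in $R$, these conditions hold if and only if $\chi:G\to(\Z/8)^\times$ is not surjective.
\end{thm}
\begin{proof}
For $p\in\mathscr P$, let $\chi_p:G\to\Z_p^\times$ be the character induced by $\chi$. By example \ref{adams}, the action of $G$ on $(\uku_R)_p=\ku_p$ is the standard action pulled back along $\chi_p$.

Clearly (b) implies (a). If (a) holds and $2\in\mathscr P$, then completing at $2$ gives an invariant refinement of $J_2$. Theorem \ref{necessary} then gives (c).

Assume (c). By theorems \ref{odd} and \ref{sufficient}, each $J_p$ with $p\in\mathscr P$ has a $G$-invariant refinement of degree $\bar\chi_p$. The map $\uJ$ gives a map from $\uku_R$ to each corner of \eqref{fracture}, and the four spaces of extensions to $(\uku_R)_{hG}$ form a pullback square. We have just found a point in the upper right space. By lemma \ref{truncated}, the bottom row is the map of sets
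\[ \Hom(G,R^\times)\lra\prod_{p\in\mathscr P}\Hom(G,\pi_1P_p). \]
Our point and the element $\chi$ both map to $(\bar\chi_p)_p$. Together they give a point of the upper left space, which proves (b).

The last assertion is lemma \ref{abelian}.
\end{proof}

\begin{thm}\label{omega}
The composite $\uku_{\Z_2}\to\pic^{ev}\Sph_2\to\pic^{ev}\Sph_2[\omega]$ factors through the homotopy orbits of $\Z_2^\times$, by a map that induces the inclusion $\Z_2^\times\subset\Z_2[\omega]^\times$ on $\pi_1$.
\end{thm}
\begin{proof}
Take $\Lambda=\Sph_2[\omega]$ in lemma \ref{F}. Completing $F$ gives a $\Z_2^\times$-invariant refinement of $\ku_2\to P(\Lambda)$ with the required degree. The map $\pic^{ev}\Lambda\to P(\Lambda)$ is an isomorphism on $\pi_i$ for $i\geq2$. We conclude with lemma \ref{truncated}, as in the preceding proof.
\end{proof}

\noindent
The stable Adams conjecture yields an $E_\infty$ Adams operation on $\MU_{(p)}$, a fact used in \cite{BHLS}. Theorem \ref{main} assembles such operations into group actions. For instance, it gives an action of all of $\Z_{(p)}^\times$ when $p$ is odd.

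\begin{cor}
Let $R\subseteq\Q$, and suppose that the conditions of theorem \ref{main} hold. Then $G$ acts on the $E_\infty$-ring $\MU_R$, with $g$ acting on $\pi_{2n}$ by $\chi(g)^n$.
\end{cor}
\begin{proof}
The factorization makes $G$ act on $\tau_{\geq2}\ku_R$ as a spectrum over $\pic^{ev}\Sph_R$. So $G$ acts on the associated $E_\infty$ Thom spectrum, which is $\MU_R$. The rational Thom class is determined by its restriction to the unit, and so it is invariant. The ring $H_\ast(\mathrm{BU};\Q)$ is generated by spherical classes, so $g$ acts on it in degree $2n$ by $\chi(g)^n$. Finally, $\pi_\ast\MU_R$ embeds in $H_\ast(\MU;\Q)$.
\end{proof}

\appendix

\section{The $K(1)$-localization of $J$ at the prime 2.}

\noindent
Write $L$ for $K(1)$-localization at $2$. We use the following published results.
\begin{enumerate}
\item[(K1)] For a spectrum $E$, the groups $\pi_\ast(LE;\Z/2)$ are obtained from $\pi_\ast(E;\Z/2)$ by inverting the Adams self-map, of degree $8$, of the Moore spectrum \cite[Section 4]{Bo1}.
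\item[(K2)] The spectrum $LE$ depends only on the pointed space $\Omega^\infty E$, and only on its base point component \cite{Bo2}.
\item[(K3)] The function spectrum from $\KU_2$ to $L\Sph$ is equivalent to $\Sigma^{-1}\KU_2$ \cite[Proposition 16]{St}.
\item[(K4)] The image of $\pi_{8j+3}\mathrm{SO}\to\pi_{8j+3}\Sph$ is a cyclic direct summand of even order \cite[Theorem 1.5]{Ad}.
\end{enumerate}

\begin{lemma}\label{generator}
The map $\Omega^\infty\ku_2\to\Map(\ku_2,LP_2)$ given by $z\mapsto J_2(z\cdot-)$ is an equivalence.
\end{lemma}
\begin{proof}
Let $D$ be the function spectrum from $\ku_2$ to $LP_2$. It is also the function spectrum from $L\ku_2=\KU_2$ to $LP_2$, and so it is a $\KU_2$-module. By (K2) we have $LP_2\simeq\Sigma L\Sph$. By (K3), $\pi_0D\cong\Z_2$ and $\pi_1D=0$. So $D$ is a free $\KU_2$-module on any element of $\pi_0D$ that is not divisible by $2$. It suffices to show that $LJ_2$ is such an element.

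If it were divisible by $2$, it would induce zero on $\pi_\ast(\KU_2;\Z/2)$, since these groups have exponent $2$. Realification $\pi_{8j+3}\mathrm U\to\pi_{8j+3}\mathrm{SO}$ is an isomorphism. By (K4), $J_2$ therefore sends a generator of $\pi_{8j+4}\ku_2$ to an element that is not divisible by $2$. Hence
\[ \Z/2=\pi_{8j+4}(\ku_2;\Z/2)\lra\pi_{8j+4}(P_2;\Z/2) \]
is injective for every $j\geq0$. The Adams self-map induces isomorphisms between the groups on the left. Passing to the colimit over $j$ and using (K1), we see that $LJ_2$ is nonzero on $\pi_4(\KU_2;\Z/2)$.
\end{proof}

\end{document}
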